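\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{asmp}[thm]{Assumption}
\numberwithin{equation}{section}

\newcommand{\BF}{\mathbb F}\newcommand{\BZ}{\mathbb Z}\newcommand{\BQ}{\mathbb Q}
\newcommand{\BC}{\mathbb C}\newcommand{\BP}{\mathbb P}\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\CE}{\mathcal E}\newcommand{\CF}{\mathcal F}\newcommand{\CK}{\mathcal K}
\newcommand{\CL}{\mathcal L}\newcommand{\CM}{\mathcal M}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\Fr}{\mathrm{Fr}}

\begin{document}
\title[The Tate conjecture for twisted hypergeometric families]{The Tate conjecture in analytic rank one\\ for twisted hypergeometric families}
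\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Tate conjecture for non-resonant self-dual twists of hypergeometric families over $\BF_q(t)$ whose analytic rank over $\BF_{q^2}(t)$ is one. The families have arbitrary even rank $n$, and the cycles have codimension $n/2$. The main step is to show that the determinant of the cohomology is algebraic, by factoring periodic difference operators. As applications, we prove the Tate conjecture for almost all members of a family of double covers of any even dimension, and the Hodge conjecture for the tensor powers of the anti-invariant cohomology of its very general complex member.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation}
Consider a motive of odd weight over a global function field. If its $L$-function has a simple zero at the center, the conjectures of Tate and of Beilinson and Bloch predict an algebraic cycle which accounts for this zero. The problem is to construct the cycle.

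For elliptic curves, the cycle is a Heegner point, as in the work of Gross and Zagier \cite{GZ}. Over function fields this was carried out by R\"uck and Tipp \cite{RT}, by Ulmer \cite{Ulm}, and by Qiu \cite{Qiu}, who also treats abelian varieties of $\GL_2$-type. In higher codimension, Yun and Zhang \cite{YZ} related derivatives of $L$-functions to cycles on moduli of shtukas; see also \cite{Bie}. To transfer such cycles to a variety given by equations, one needs a further case of the Tate conjecture (compare \cite{LW}).

In this paper we construct the cycle directly for twists of hypergeometric families of any even rank. In rank four these include pencils of Calabi--Yau threefolds.

\subsection{Main results}

\subsubsection{Twisted hypergeometric families}
Let $k=\overline{\BF}_p$ and $n\geq2$. A \emph{datum} consists of a finite nonempty set $\Sigma\subset k-\{0,1\}$ and of exponents
$$\alpha_i,\ \beta_i\quad(i\in\BZ/n),\qquad c_s\quad(s\in\Sigma)$$
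in $\BZ_{(p)}/\BZ$. Put
$$m=|\Sigma|,\qquad N=nm+1,\qquad c=\sum_sc_s,\qquad \delta_{i,j}=\alpha_i+\beta_j+c.$$

\begin{asmp}[Non-resonance]\label{nonres}
All of $\alpha_i$, $\beta_j$, $c_s$, $\delta_{i,j}$ are nonzero.
\end{asmp}

This assumption is in force throughout. Let
$$U=\{(x_1,\dots,x_n)\in(\Gm-\{1\})^n:\ t:=x_1\cdots x_n\notin\Sigma\}.$$
For a unit $u$, let $[u]^\alpha$ be the associated Kummer sheaf. Define
\begin{equation}\label{L}
\CL=\bigotimes_i[x_i]^{\alpha_i}[1-x_i]^{-\delta_{i,i}}\otimes\bigotimes_s[t-s]^{c_s},\qquad H=H^n_c(U,\CL).
\end{equation}
This is Euler's model of the hypergeometric family of rank $n$ over the $t$-line, twisted by a tame character. The condition $\delta_{i,j}\neq0$ says that the family is irreducible. The conditions $\alpha_i,\beta_j\neq0$ say that the twist has no inertia invariants at $0$ and $\infty$. We will see that $\dim H=N$.

Let $e$ be a common denominator of the exponents, prime to $p$. Then $H$ is an eigenspace of $\mu_e$ in the middle cohomology of the cover
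\begin{equation}\label{Y}
Y:\quad y^e=D(t)\prod_ix_i^{e\alpha_i}(1-x_i)^{-e\delta_{i,i}}
\end{equation}
of $U$, and also of a projective model of $Y$. Here $D$ is a polynomial with zero set $\Sigma$ and multiplicities $ec_s$ modulo $e$.

\subsubsection{Analytic rank one}
Suppose that $n$ is even, $e\mid q-1$ and $D\in\BF_q[t]$. We consider two kinds of self-duality.
\begin{itemize}
\item[(S)] We have $D=d^{e/2}$ with $d\in\BF_q[t]$ squarefree, and there is an involution $\sigma$ of the set $\BZ/n$, without fixed points, such that $\alpha_{\sigma i}=-\alpha_i$ and $\beta_{\sigma i}=-\beta_i$.
\item[(U)] We have $q=q_0^2$, $e\mid q_0+1$ and $D\in\BF_{q_0}[t]$.
\end{itemize}
Case (S) is that of quadratic twists of symplectic hypergeometric families. Case (U) imposes no symmetry on the exponents, and allows $p=2$.

Let $\Fr$ be the geometric Frobenius of $\BF_q$. The $L$-function of the twisted family over $\BF_q(t)$ is $\det(1-T\,\Fr\mid H)$. Put $\varphi=q^{-n/2}\Fr$, and let $H^{\mathrm{Tate}}$ be the generalized eigenspace of $\varphi^2$ for the eigenvalue $1$. Its dimension is the analytic rank over $\BF_{q^2}(t)$. The Tate conjecture predicts that it is spanned by classes of cycles of codimension $n/2$.

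\begin{thm}\label{main}
Assume \textup{(S)} or \textup{(U)}. If the analytic rank over $\BF_{q^2}(t)$ is one, then $H^{\mathrm{Tate}}$ is spanned by an algebraic class.
\end{thm}

Since $N$ is odd, this analytic rank is always odd. So there is always a cycle to be found, and the hypothesis says that the rank is as small as possible.

\subsubsection{Double covers}
Let $n$ be even and $m$ odd. Call a polynomial $d$ \emph{admissible} if it is squarefree of degree $m$ and $d(0)d(1)\neq0$. Taking all exponents equal to $1/2$, we obtain
$$Y_d:\quad y^2=d(x_1\cdots x_n)\prod_{i=1}^nx_i(1-x_i),$$
and $H=H_d$ is the part of its cohomology on which $y\mapsto-y$ acts by $-1$. For $n=2$ this is a quadratic twist of the Legendre family. For $n=4$ it is a twisted pencil of Calabi--Yau threefolds.

\begin{cor}\label{almostall}
Let $p$ be odd. Let $m$ be prime to $p$ and large in terms of $n$. As $q\to\infty$ through powers of $p$, the following holds for a proportion $1-o(1)$ of the admissible $d\in\BF_q[t]$: the Tate classes in $H_d$ over $\overline\BF_p$ form a line, and this line is spanned by an algebraic class.
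\end{cor}

\begin{cor}\label{hodge}
Let $d\in\BC[t]$ be admissible. Then $\bigwedge^NH_d\subset H_d^{\otimes N}$ is spanned by an algebraic class. If $m$ is large in terms of $n$ and $d$ is very general, then all Hodge classes in all tensor powers of $H_d$ are algebraic.
\end{cor}

\subsubsection{Generality of Theorem \ref{main}}
We do not solve the rank one problem for arbitrary motives, since the construction is special to hypergeometric families. We prove no height formula. Our hypothesis concerns $\BF_{q^2}(t)$, and is stronger than analytic rank one over $\BF_q(t)$. For elliptic curves, \cite{Ulm} and \cite{Qiu} give more. The new content of the theorem is for $n\geq4$.

\subsection{Determinant strategy}
Instead of a cycle on $Y$, we first construct a cycle on an $N$-fold product. Let $\psi(u)$ be the Artin--Schreier sheaf of a function $u$. For $\delta\neq0$, the \emph{Gauss line} is
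$$G(\delta)=H^1_c(\Gm,[r]^\delta\psi(r)).$$

\begin{thm}\label{det}
For every datum satisfying Assumption \ref{nonres}, there is a nonzero algebraic map
$$H^{\otimes N}\otimes\bigotimes_iG(\delta_{i,i})^{\otimes N}\longrightarrow\bigotimes_i\big(G(\alpha_i)\otimes G(\beta_i)\big)\otimes\bigotimes_sG(c_s)^{\otimes n}\otimes\bigotimes_{i,j}G(\delta_{i,j})^{\otimes m}$$
which is alternating in the $N$ copies of $H$.
\end{thm}

No self-duality is assumed here. In the self-dual cases the Gauss lines cancel in pairs, so $\bigwedge^NH$ is algebraic. Contracting it with polynomials in Frobenius then gives Theorem \ref{main}.

To prove Theorem \ref{det}, we regard a point of $U$ as a periodic difference operator of order one. Composition gives a map $\pi:U^N\to\CM$ to a space of operators of order $N$. For this value of $N$, the space $\CM$ is a linear section of a product of general linear groups, and its twisted cohomology is a line. So $\pi^*\pi_*$ has rank at most one. On the other hand, Schur's lemma shows that $\pi^*\pi_*$ is a nonzero linear combination of permutations. Together these two facts force $\pi_*$ to be the determinant.

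\subsection{Structure of the paper}
Part 1 proves Theorem \ref{det}. Section \ref{sec:hyp} treats algebraic classes and hypergeometric sheaves. Section \ref{sec:op} computes the cohomology of $\CM$, and Section \ref{sec:det} studies $\pi$. In Part 2 we deduce Theorem \ref{main} and its corollaries.

\subsection{Related works}

\subsubsection{}
On the level of Frobenius eigenvalues, Theorem \ref{det} is a case of Laumon's product formula \cite{Lau}. What we prove is that the identity is induced by a cycle. For sheaves of rank one on a curve, the model is Deligne's use of symmetric powers \cite{Del1}; Schoen \cite{Sch} used the same geometry to construct Hodge cycles.

The space $\CM$ is a geometric form of a Godement--Jacquet integral \cite{GJ} for the rigid automorphic data of Heinloth, Ng\^o and Yun \cite{HNY} and of Kamgarpour and Yi \cite{KY}. We do not use their theorems. Its cohomology is computed as for Kondo's matrix Gauss sums \cite{Kon}. Operators of order one are the whirls of Lam and Pylyavskyy \cite{LP}, and refactoring their products is the geometric $R$-matrix.

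\subsubsection{}
The recent preprints \cite{OA1} and \cite{OA2} treat the Tate conjecture for abelian varieties over finite fields and the Hodge conjecture for products of K3 surfaces. The motives considered here are not known to be of either type in general, and we use neither result.

\subsection{Notations}
Cohomology is geometric, with coefficients in $\Ql$ for a prime $\ell\neq p$. We omit Tate twists. We fix a nontrivial additive character of $\BF_p$ and an embedding $k^\times\subset\Ql^\times$. Over $k$, multiplying $u$ by a constant does not change $[u]^\alpha$. We put $B=\Gm-\Sigma$.

\part{The determinant}

\section{Hypergeometric cohomology}\label{sec:hyp}

\subsection{Algebraic classes}\label{alg}
Let $X$ be a smooth affine variety and $\CF$ a rank one local system of finite order. Call $(X,\CF)$ \emph{clean} if it is a finite product of pairs of the following two types:
\begin{itemize}
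\item[(1)] $\CF$ is tame, and $X$ has a smooth projective compactification with strict normal crossing boundary, along every component of which $\CF$ is ramified;
\item[(2)] $(\Gm,[r]^\delta\psi(\pm r))$ with $\delta\neq0$.
\end{itemize}
For the inclusion $j$ into the product of the compactifications, we have $j_!\CF=Rj_*\CF$. So $H_c^*(X,\CF)=H^*(X,\CF)$. As $X$ is affine, this space lies in degree $\dim X$. We denote it by $H(X,\CF)$. Its dual is $H(X,\CF^{-1})$.

The space $H(X,\CF)$ is an eigenspace in the cohomology of a finite abelian cover of $X$. A class is \emph{algebraic} if it is the projection of the class of a cycle with $\Ql$-coefficients on this cover. In particular, a cycle of middle dimension on $X$, with a trivialization of $\CF$ on its components, defines an algebraic class. A linear map between two such spaces is algebraic if it is given by an algebraic class on the product.

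Algebraic maps are stable under tensor product, transposition and composition. To see the last point, normalize the compactification of each factor in its cover. The resulting projective variety has tame quotient singularities, and the relevant eigenspace of its cohomology is $H(X,\CF)$. So we may take closures of cycles and compose them there, using intersection theory with rational coefficients \cite{Vis}.

For example, $r\mapsto-r$ identifies $G(-\delta)$ with the dual of $G(\delta)$. Hence $G(\delta)\otimes G(-\delta)$ and its dual are spanned by algebraic classes.

\begin{lem}\label{clean}
The pair $(U,\CL)$ is clean.
\end{lem}

\begin{proof}
Consider the $n+1$ characters $x_1,\dots,x_n,t$ of $\Gm^n$. Their kernels in the cocharacter space cut out a projective fan, with rays spanned by $\pm e_i$ and $e_i-e_j$. These are the roots of $A_n$, so every linearly independent subset of them is part of a lattice basis. A projective simplicial refinement without new rays therefore gives a smooth projective toric variety $\bar U$. Each of the $n+1$ characters extends to a morphism $\bar U\to\BP^1$.

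The complement of $U$ consists of the toric boundary and the divisors $x_i=1$ and $t=s$. Since $1\notin\Sigma$, at most $n$ of the latter pass through any point. Any $n$ of the characters form a basis of the character lattice. So these divisors meet each other and the toric orbits transversally.

By \eqref{L}, the exponents of $\CL$ along the divisors of $e_i$, $-e_j$, $e_i-e_j$ are $\alpha_i$, $\beta_j$, $\delta_{i,j}$. Along $x_i=1$ and $t=s$ they are $-\delta_{i,i}$ and $c_s$. All are nonzero.
\end{proof}

\subsection{Scaling}
We will use one vanishing argument several times.

\begin{lem}\label{scale}
Let $\Gm^n$ act on a variety $Z$, and let $f:Z\to S$ be an invariant morphism. Let $\CF$ be a local system whose pullback under the action is $\boxtimes_i[r_i]^{\delta_i}\boxtimes\CF$, with all $\delta_i\neq0$. Let $F_1,\dots,F_n$ be functions with $F_i(rz)=r_iF_i(z)$. Put
$$Z^\circ=\{F_1\cdots F_n\neq0\},\qquad Z^1=\{F_1=\dots=F_n=1\},\qquad\CF'=\CF\otimes\psi\Big(\sum_iF_i\Big).$$
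Then the open immersion $\Gm^n\times Z^1\cong Z^\circ\subset Z$ induces an isomorphism
$$Rf_!(\CF|_{Z^1})\otimes\bigotimes_iG(\delta_i)[-1]\xrightarrow{\ \sim\ }Rf_!\CF'.$$
\end{lem}

\begin{proof}
By the K\"unneth formula, the left side is $Rf_!(\CF'|_{Z^\circ})$. Stratify $Z-Z^\circ$ by the set of $i$ for which $F_i=0$. On a stratum where $F_i=0$, the $i$th copy of $\Gm$ preserves $f$ and $\sum F_j$. So $\CF'$ is equivariant there against the nontrivial sheaf $[r]^{\delta_i}$. If $C$ is a compactly supported cohomology group of a fiber of this stratum, the constant sheaf $C$ on $\Gm$ is thus isomorphic to $C\otimes[r]^{\delta_i}$. Hence $C=0$.
\end{proof}

\subsection{Shifted data}
For $h\in\BZ$, replace $\beta_i$ by $\beta_{i-h}$ in the datum. Assumption \ref{nonres} is preserved. Let $\CL_h$ be the resulting sheaf on $U$, and put
$$H_h=H(U,\CL_h),\qquad K_h=Rt_!\CL_h[n],\qquad\Gamma_h=\bigotimes_iG(\delta_{i,i-h}).$$
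Thus $H_0=H$. Let
$$E=\Big\{(a,b)\in\Gm^n\times\Gm^n:\ t:=\prod_i(-a_i/b_i)\notin\Sigma\Big\},$$
with the sheaf
$$\CE=\bigotimes_i[a_i]^{\alpha_i}[b_i]^{\beta_i+c}\psi(a_i+b_i)\otimes\bigotimes_s[t-s]^{c_s}.$$
Then $K=Rt_!\CE[2n]$ is the restriction to $B$ of the hypergeometric complex with exponents $(\alpha_i)$ and $(-\beta_j-c)$, twisted by $\bigotimes_s[t-s]^{c_s}$. The two lists of exponents are disjoint because $\delta_{i,j}\neq0$.

\begin{thm}[Katz {\cite[Theorem 8.4.2]{Kat1}}]\label{katz}
A hypergeometric complex on $\Gm$ with two disjoint lists of $n$ exponents is a simple perverse sheaf. It is everywhere tame, has generic rank $n$, is lisse outside $t=1$, and has Euler characteristic one. The natural map from its $!$-version to its $*$-version is an isomorphism.
\end{thm}

\begin{lem}\label{shift}
\textup{(1)} Each $K_h$ is a simple perverse sheaf on $B$ with full support, and the map $Rt_!\CL_h\to Rt_*\CL_h$ is an isomorphism.

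\textup{(2)} We have $\dim H_h=N$.

\textup{(3)} There is an isomorphism $K_0\otimes\Gamma_0\cong K_h\otimes\Gamma_h$ which induces an algebraic isomorphism $H\otimes\Gamma_0\to H_h\otimes\Gamma_h$.
\end{lem}

\begin{proof}
Let the $i$th copy of $\Gm$ act on $E$ by scaling $a_i$ and $b_{i-h}$, and put $F_i=a_i+b_{i-h}$. The map $t$ is invariant, and the exponents of equivariance are $\delta_{i,i-h}$. The locus where all $F_i=1$ is identified with $U$ by $x_i=-a_i/b_{i-h}$. There $b_{i-h}=(1-x_i)^{-1}$, so the Kummer part of $\CE$ restricts to $\CL_h$. Lemma \ref{scale} gives $K_h\otimes\Gamma_h\cong K$. Applying the same lemma to $\CE^{-1}$ and dualizing gives the analogous isomorphism for $Rt_*$. Now (1) follows from Theorem \ref{katz}.

Removing a point of $\Sigma$ increases the Euler characteristic of the hypergeometric complex by $n$, and a tame twist of rank one does not change it. This proves (2).

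Let $E_h\cong\Gm^n\times U$ be the open subset of $E$ where all $a_i+b_{i-h}\neq0$. The isomorphisms $K_0\otimes\Gamma_0\cong K\cong K_h\otimes\Gamma_h$ induce the composite
$$H^{2n}_c(E_0,\CE)\to H^{2n}_c(E,\CE)\to H^{2n}(E,\CE)\to H^{2n}(E_h,\CE).$$
It is given by the diagonal cycle $E_0\cap E_h\subset E_0\times E_h$. This proves (3).
\end{proof}

\section{Periodic difference operators}\label{sec:op}

\subsection{Operators of order $N$}
Consider operators on sequences $\xi=(\xi_i)_{i\in\BZ}$ of the form
$$(M\xi)_i=\sum_{j=0}^Nm_{i,j}\,\xi_{i+j},\qquad m_{i+n,j}=m_{i,j}.$$
For $z\neq0$, let $\Xi_z$ be the $n$-dimensional space of sequences with $\xi_{i+n}=z\xi_i$, and let $M(z)$ be the restriction of $M$ to $\Xi_z$. Define $\CM$ by the conditions
$$\sum_jm_{i,j}=1,\qquad m_{i,0}\,m_{i,N}\neq0,\qquad\det M(s)\neq0$$
for all $i$ and all $s\in\Sigma$. The first condition says that $M$ fixes the constant sequences. The variety $\CM$ is smooth of dimension $nN$. It carries the sheaf
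$$\CK=\bigotimes_i[m_{i,0}]^{\alpha_i}[m_{i,N}]^{\beta_i}\otimes\bigotimes_s[\det M(s)]^{c_s}.$$

\subsection{Coordinates}
Let $\mathbf G=\Gm^n\times\Gm^n\times\GL_n^\Sigma$, with coordinates $(u_i,v_i,g_s)$. Put
$$F_i=u_i+v_i+\sum_s(g_s)_{ii}.$$

\begin{lem}\label{coord}
The variety $\CM$ is isomorphic to $\{F_1=\dots=F_n=1\}\subset\mathbf G$, in such a way that $\CK$ is the restriction of $\bigotimes_i[u_i]^{\alpha_i}[v_i]^{\beta_i}\otimes\bigotimes_s[\det g_s]^{c_s}$.
\end{lem}

\begin{proof}
For $1\leq i\leq n$ and $0\leq j<n$, let $R_{i,j}(z)=\sum_lm_{i,j+nl}z^l$. For $\xi\in\Xi_z$ we have
$$(M\xi)_i=\sum_{j=0}^{n-1}R_{i,j}(z)\,\xi_{i+j}.$$
Since $N=nm+1$, the polynomials $R_{i,0}$ and $R_{i,1}$ have degree at most $m$, and the others have degree at most $m-1$. The constant term of $R_{i,0}$ is $m_{i,0}$, and the coefficient of $z^m$ in $R_{i,1}$ is $m_{i,N}$. By interpolation at the $m$ nonzero points of $\Sigma$, the numbers $m_{i,0}$, $m_{i,N}$ and the entries of the matrices $M(s)$ are linear coordinates on the space of all operators.

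It remains to express the row sums. Let
$$P(z)=\prod_s(z-s),\qquad f_i(z)=z^{-1}R_{i,0}(z)+\sum_{j=1}^{n-1}R_{i,j}(z).$$
Then $f_i(1)=\sum_jm_{i,j}$. The residue theorem for $f_i(z)\,dz/((z-1)P(z))$ gives
\begin{equation}\label{res}
\frac{f_i(1)}{P(1)}=\frac{m_{i,0}}{P(0)}+m_{i,N}+\sum_s\frac{f_i(s)}{(1-s)P'(s)}.
\end{equation}

Let $\xi^{(j)}\in\Xi_s$ be the sequence whose terms of indices $j+1,\dots,j+n$ are $1$. Its term of index $j$ is $s^{-1}$, so $f_i(s)=(M\xi^{(i)})_i$. The difference $\xi^{(j)}-\xi^{(j-1)}$ is supported on the class of $j$ modulo $n$, and it is nonzero because $s\neq1$. Also $\xi^{(0)}=s\xi^{(n)}$. Hence $\xi^{(1)},\dots,\xi^{(n)}$ is a basis of $\Xi_s$. Define
$$u_i=\frac{P(1)}{P(0)}m_{i,0},\qquad v_i=P(1)m_{i,N},\qquad(g_s)_{ij}=\frac{P(1)}{(1-s)P'(s)}(M\xi^{(j)})_i.$$
These are again linear coordinates, and $\det g_s$ is a nonzero constant times $\det M(s)$. By \eqref{res}, the $i$th row sum is $F_i$.
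\end{proof}

We also write $\CK$ for the sheaf on $\mathbf G$ in the lemma.

\subsection{Cohomology}
Let $\mathbf B=\mathbf T\mathbf N\subset\mathbf G$ be the subgroup where every $g_s$ is upper triangular, with $\mathbf T$ diagonal and $\mathbf N$ unipotent. Put $\CM_{\mathbf B}=\CM\cap\mathbf B$ and $\CM_{\mathbf T}=\CM\cap\mathbf T$. The projection $\CM_{\mathbf B}\to\CM_{\mathbf T}$ is a trivial bundle of affine spaces, and $\CK|_{\CM_{\mathbf B}}$ is pulled back along it.

The variety $\CM_{\mathbf T}$ is a product of $n$ complements of $m+3$ hyperplanes in general position in $\BP^{m+1}$. The exponents of $\CK$ on the $i$th factor are $\alpha_i$, $\beta_i$, the $c_s$, and $-\delta_{i,i}$. So $(\CM_{\mathbf T},\CK)$ is clean. Let $J=H(\CM_{\mathbf T},\CK)$.

\begin{prop}\label{line}
\textup{(1)} The space $J$ is a line, and there is an algebraic isomorphism
$$J\otimes\Gamma_0\to\bigotimes_i\big(G(\alpha_i)\otimes G(\beta_i)\big)\otimes\bigotimes_sG(c_s)^{\otimes n}.$$

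\textup{(2)} Restriction to $\CM_{\mathbf B}$, followed by integration along the affine spaces, is an isomorphism $H^{nN}_c(\CM,\CK)\to J$.
\end{prop}

\begin{proof}
Let the $i$th copy of $\Gm$ scale $u_i$, $v_i$ and the $i$th row of every $g_s$. This action preserves $\mathbf G$, $\mathbf B$ and $\mathbf T$. The exponents of equivariance of $\CK$ are $\delta_{i,i}$. Put
$$F=\sum_iF_i=\sum_i(u_i+v_i)+\sum_s\mathrm{tr}\,g_s.$$
For $Z=\mathbf G,\mathbf B,\mathbf T$, Lemma \ref{scale} gives isomorphisms
\begin{equation}\label{exp}
H_c^*(\CM\cap Z,\CK)\otimes\Gamma_0\cong H_c^{*+n}(Z,\CK\otimes\psi(F)),
\end{equation}
compatible with restriction. For $Z=\mathbf T$, the right side is the product of Gauss lines in (1), and the map is given by the graph of an open immersion. This proves (1).

Let $\mathbf N$ act on $\mathbf G$ by right multiplication. The sheaf $\CK$ is constant on each orbit, and $F$ is an affine-linear function on it. A matrix $g$ satisfies $\mathrm{tr}(g\nu)=0$ for all strictly upper triangular $\nu$ if and only if $g$ is upper triangular. So $F$ is nonconstant on every orbit in $\mathbf G-\mathbf B$. On such an orbit $\psi(F)$ has no compactly supported cohomology. Therefore
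$$H_c^*(\mathbf G-\mathbf B,\CK\otimes\psi(F))=0.$$
By \eqref{exp}, restriction from $\CM$ to $\CM_{\mathbf B}$ is an isomorphism. Integration along the fibers is an isomorphism which lowers the degree by $mn(n-1)$. Since $nN-mn(n-1)=n(m+1)=\dim\CM_{\mathbf T}$, we obtain (2).
\end{proof}

\section{Proof of Theorem \ref{det}}\label{sec:det}

\subsection{The product map}
To $x\in U$ attach the operator
$$(W\xi)_i=a_i\xi_i+b_i\xi_{i+1},\qquad a_i=\frac{x_i}{x_i-1},\quad b_i=\frac1{1-x_i}.$$
Then $a_i+b_i=1$, and
\begin{equation}\label{detW}
\det W(z)=(-1)^n\,b_1\cdots b_n\,(t-z).
\end{equation}
We identify $x$ with $W$. Define
$$\pi:U^N\to\CM,\qquad(W_0,\dots,W_{N-1})\mapsto W_0W_1\cdots W_{N-1}.$$
If $W_h$ has coefficients $a_{h,i},b_{h,i}$, then the product has
$$m_{i,0}=\prod_ha_{h,i},\qquad m_{i,N}=\prod_hb_{h,i+h}.$$
Together with \eqref{detW}, this shows that $\pi$ takes values in $\CM$ and that
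$$\CF:=\pi^*\CK\cong\CL_0\boxtimes\CL_1\boxtimes\dots\boxtimes\CL_{N-1}.$$
Let $\tau=(t_0,\dots,t_{N-1}):U^N\to B^N$. Let $B^\circ\subset B^N$ be the open set where the coordinates are distinct and different from $1$.

\begin{lem}\label{factor}
Let $\mathbf x,\mathbf x'\in U^N$ satisfy $\pi(\mathbf x)=\pi(\mathbf x')$.

\textup{(1)} We have $\tau(\mathbf x)=w\,\tau(\mathbf x')$ for some $w$ in the symmetric group $S_N$.

\textup{(2)} If $\tau(\mathbf x)=\tau(\mathbf x')\in B^\circ$, then $\mathbf x=\mathbf x'$.
\end{lem}

\begin{proof}
Let $M=\pi(\mathbf x)$. By \eqref{detW}, the $t_h$ are the roots of $\det M(z)$. This proves (1).

In (2), the matrices $W_h(t_0)$ and $W'_h(t_0)$ are invertible for $h\geq1$. So $M(t_0)$, $W_0(t_0)$ and $W_0'(t_0)$ have the same image. A nonzero functional annihilating this image is a sequence $\eta$ with $\eta_{i+n}=t_0^{-1}\eta_i$ and
$$\eta_ia_{0,i}+\eta_{i-1}(1-a_{0,i-1})=0.$$
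The same equation holds for $a'_{0,i}$. As $a_{0,i}\neq0,1$, every $\eta_i$ is nonzero. Subtracting the two equations, we see that $y_i=\eta_i(a_{0,i}-a'_{0,i})$ is independent of $i$. But $y_{i+n}=t_0^{-1}y_i$ and $t_0\neq1$. So $y_i=0$ and $W_0=W_0'$. We can cancel this factor, because $W_0(z)$ is invertible for general $z$, and repeat.
\end{proof}

\subsection{The self-correspondence}
The varieties $U^N$ and $\CM$ are smooth of the same dimension $nN$. So there is a Gysin map
$$\pi_*:\bigotimes_{h=0}^{N-1}H_h=H_c^{nN}(U^N,\CF)\to H_c^{nN}(\CM,\CK).$$
Choose generators of the lines $\Gamma_h$. Lemma \ref{shift}(3) then identifies every $K_h$ with $K_0$, and $\bigotimes_hH_h$ with $H^{\otimes N}$.

\begin{prop}\label{alternating}
The map $\pi_*$ is nonzero and alternating on $H^{\otimes N}$.
\end{prop}

\begin{proof}
Let $\Theta$ be the endomorphism of $H^{\otimes N}$ given by
$$H_c^{nN}(U^N,\CF)\xrightarrow{\pi_*}H_c^{nN}(\CM,\CK)\to H^{nN}(\CM,\CK)\xrightarrow{\pi^*}H^{nN}(U^N,\CF).$$
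It is induced by the refined pullback of the diagonal of $\CM$ under $\pi\times\pi$. This class is represented by a cycle of dimension $nN$ on $U^N\times_\CM U^N$, where $\CF^{-1}\boxtimes\CF$ is canonically trivial. By Lemma \ref{factor}(1), each component $Z$ of this cycle lies in
$$X_w=\{(\mathbf x,\mathbf x'):\tau(\mathbf x)=w\,\tau(\mathbf x')\}$$
for some $w\in S_N$. By adjunction and base change, the Borel--Moore homology of $X_w$ satisfies
$$H^{\mathrm{BM}}_{2nN}(X_w,\CF^{-1}\boxtimes\CF)=\Hom\big(R\tau_!\CF,\ w_*R\tau_*\CF\big).$$
So the action of $Z$ on cohomology is induced by a morphism of complexes on $B^N$.

By Lemma \ref{shift}(1), both $R\tau_!\CF[nN]$ and $R\tau_*\CF[nN]$ are the simple perverse sheaf $K_0^{\boxtimes N}$, which has full support. By Schur's lemma, the above $\Hom$ is a line, spanned by the permutation of the factors. Thus $Z$ acts on $H^{\otimes N}$ by a multiple of that permutation. If $Z$ does not dominate $B^N$, then the morphism vanishes on a dense open set, so the multiple is zero. We obtain
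$$\Theta=\sum_{w\in S_N}\lambda_w\,w,$$
where $\lambda_1$ is the contribution of the components in $X_1$ which dominate $B^N$.

Over $B^\circ$, the varieties $X_w$ are disjoint. By Lemma \ref{factor}(2), the part of $U^N\times_\CM U^N$ in $X_1$ is there set-theoretically the diagonal. The diagonal has the expected dimension $nN$. So it occurs in the cycle with positive multiplicity, and $\lambda_1$ is a positive integer.

Since $\dim H=N$, the group algebra of $S_N$ acts faithfully on $H^{\otimes N}$. Hence $\Theta\neq0$. By Proposition \ref{line}, the target of $\pi_*$ is a line. Therefore $\ker\pi_*=\ker\Theta$ is a hyperplane. As $\Theta$ commutes with the diagonal action of $\GL(H)$, the quotient by this hyperplane is a character of $\GL(H)$. It has degree $N=\dim H$, so it is the determinant. Thus $\pi_*$ factors through $\bigwedge^NH$.
\end{proof}

\subsection{The determinant cycle}\label{cycle}
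Let $\theta:\bigotimes_hH_h\to J$ be the composite of $\pi_*$ with the isomorphism of Proposition \ref{line}(2). By base change and the projection formula, it is induced by the refined pullback $\pi^![\CM_{\mathbf B}]$, placed in $U^N\times\CM_{\mathbf T}$ by the graph of the projection $\pi^{-1}(\CM_{\mathbf B})\to\CM_{\mathbf T}$. The sheaf $\CF^{-1}\boxtimes\CK$ is trivial on this graph. So $\theta$ is algebraic.

Among $h=0,\dots,N-1$, the class $0$ modulo $n$ occurs $m+1$ times, and every other class occurs $m$ times. Hence
$$\bigotimes_h\Gamma_h=\Gamma_0\otimes\Pi,\qquad\Pi:=\bigotimes_{i,j}G(\delta_{i,j})^{\otimes m}.$$
Lemma \ref{shift}(3) and $\theta$ now give an algebraic map
$$H^{\otimes N}\otimes\Gamma_0^{\otimes N}\xrightarrow{\ \sim\ }\Big(\bigotimes_hH_h\Big)\otimes\Gamma_0\otimes\Pi\longrightarrow J\otimes\Gamma_0\otimes\Pi.$$
It is nonzero and alternating by Proposition \ref{alternating}. Composing with the isomorphism of Proposition \ref{line}(1) proves Theorem \ref{det}.\qed

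\part{Applications}

\section{The Tate conjecture}
In this section $n$ is even, and (S) or (U) holds.

\subsection{Self-duality}

\begin{lem}\label{form}
There is an algebraic nondegenerate bilinear form $\langle\cdot,\cdot\rangle$ on $H$ which is invariant under $\varphi$.
\end{lem}

\begin{proof}
The space $H^\vee=H(U,\CL^{-1})$ is the opposite eigenspace of $\mu_e$ in the cohomology of $Y$. The Poincar\'e pairing between $H$ and $H^\vee$ is algebraic and $\varphi$-invariant. So it suffices to give an algebraic isomorphism $H\to H^\vee$ commuting with $\Fr$.

In case (S), choose the integer exponents in \eqref{Y} so that they change sign under $\sigma$. Then $(x,y)\mapsto(\sigma x,d(t)/y)$ is an automorphism of $Y$ over $\BF_q$ which inverts the action of $\mu_e$. In case (U), the $q_0$-Frobenius morphism of $Y$ inverts the action of $\mu_e$, since $q_0\equiv-1$ modulo $e$. In either case we take the induced map on cohomology.
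\end{proof}

\begin{lem}\label{volume}
The line $\bigwedge^NH\subset H^{\otimes N}$ is spanned by an algebraic class.
\end{lem}

\begin{proof}
Apply Theorem \ref{det} to the datum with all exponents negated, whose cohomology is $H^\vee$. It suffices to show that the two products of Gauss lines in that theorem, and their duals, are spanned by algebraic classes. We then obtain a nonzero algebraic alternating $N$-form on $H^\vee$, which is the required class.

In case (S), we have $c_s=1/2$ and $\delta_{\sigma i,\sigma j}=-\delta_{i,j}$. Since $\sigma$ has no fixed point and $n$ is even, both products split into pairs $G(\delta)\otimes G(-\delta)$. These were treated in \ref{alg}.

In case (U), every Gauss line which occurs lies in $H^1$ of the curve $y^p-y=x^e$. Over $k$, this curve is a quotient of the Hermitian curve $y^{q_0}+y=x^{q_0+1}$, so it is supersingular. The second cohomology of its square is therefore spanned by divisors. Thus the tensor product of any two of these lines, or of their duals, is spanned by an algebraic class. Both products have an even number of factors, because $n$ is even.
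\end{proof}

\subsection{Proof of Theorem \ref{main}}
The form of Lemma \ref{form} pairs the generalized eigenspaces of $\varphi$ for $\lambda$ and $\lambda^{-1}$ perfectly. From each pair $\{\lambda,\lambda^{-1}\}$ of eigenvalues with $\lambda\neq\pm1$, choose one. Let $H_+$ be the sum of the generalized eigenspaces for the chosen eigenvalues, and $H_-$ the sum for their inverses. Then
$$H=H^{\mathrm{Tate}}\oplus H_+\oplus H_-.$$
The three projectors $P_0,P_+,P_-$ are polynomials in $\Fr$, so they are algebraic.

By hypothesis, $H^{\mathrm{Tate}}$ is spanned by one vector $\zeta$. Put $r=(N-1)/2$. Choose bases $(\epsilon_i)$ of $H_+$ and $(\epsilon'_i)$ of $H_-$ with $\langle\epsilon_i,\epsilon'_i\rangle=1$, and $\langle\epsilon_i,\epsilon_j'\rangle=0$ for $i\neq j$. By Lemma \ref{volume}, the antisymmetrization of
$$\zeta\otimes\epsilon_1\otimes\epsilon_1'\otimes\dots\otimes\epsilon_r\otimes\epsilon_r'$$
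is algebraic. Apply to it the algebraic map
$$P_0\otimes\langle P_+\cdot,P_-\cdot\rangle^{\otimes r}:H^{\otimes N}\to H.$$
The only terms which survive are those which fix $\zeta$ and permute the ordered pairs $(\epsilon_i,\epsilon_i')$. These permutations are even, so the image is $r!\,\zeta$. Hence $\zeta$ is algebraic.\qed

\section{Double covers}

\subsection{Monodromy}
As $d$ varies among the admissible polynomials, the compactification in Lemma \ref{clean} varies in a family with relative normal crossing boundary, over $\BZ[1/2]$. So the spaces $H_d$ form a local system. It carries the intersection form, which is symmetric since $n$ is even. It is the family of quadratic twists of a fixed irreducible, tame, symplectic hypergeometric sheaf. We use the following case of a theorem of Katz.

\begin{thm}[Katz {\cite[Theorem 5.5.1]{Kat2}}]\label{mono}
Let $p$ be odd. If $m$ is prime to $p$ and large in terms of $n$, then the geometric monodromy group of $(H_d)_d$ in characteristic $p$ contains $\SO(N)$.
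\end{thm}

By specialization to a prime not dividing $2m$, the same holds over $\BC$.

\subsection{Proof of Corollary \ref{almostall}}
The characteristic polynomial of $\varphi$ on $H_d$ has degree $N$ and rational coefficients. So only finitely many roots of unity, depending on $N$, can be eigenvalues. In each component of the compact group $\mathrm O(N)$, consider the elements which have at least two eigenvalues, counted with multiplicity, in this finite set. Since $N$ is odd, they form a closed subset of measure zero.

By Theorem \ref{mono} and Deligne's equidistribution theorem \cite[3.5]{Del2}, for a proportion $1-o(1)$ of the admissible $d$, the only root of unity among the eigenvalues is one simple eigenvalue $\pm1$. For these $d$, the space of Tate classes over $\overline\BF_p$ is the line $H_d^{\mathrm{Tate}}$. It is algebraic by case (S) of Theorem \ref{main}.\qed

\subsection{Proof of Corollary \ref{hodge}}
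When all exponents are $1/2$, we have $\CL_h=\CL$ for all $h$. The map $\pi$ and the cycle $\pi^![\CM_{\mathbf B}]$ of \ref{cycle} involve no Artin--Schreier sheaf, and are defined over $\BC$. They give an algebraic map $\theta:H_d^{\otimes N}\to J$.

Spread these data out over a finitely generated ring, and specialize to a closed point of odd characteristic. The cohomology groups are preserved, because the compactifications have relative normal crossing boundary and the sheaves are tame. Refined pullback commutes with specialization. So $\theta$ is nonzero and alternating by Propositions \ref{line} and \ref{alternating}.

The line $J$ is the $n$th tensor power of a self-dual line, and $n$ is even. Hence $J$ and its dual are spanned by products of diagonals. It follows that $\bigwedge^NH_d$ is spanned by an algebraic class. As this line is defined over $\BQ$ in Betti cohomology, the class can be taken with rational coefficients.

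For very general $d$, every Hodge class in a tensor power of $H_d$ is fixed by a subgroup of finite index in the monodromy group. By Theorem \ref{mono}, it is fixed by $\SO(N)$. By the first fundamental theorem of invariant theory, it is a linear combination of permutations of tensor products of the intersection form and the determinant. The intersection form is the class of the diagonal, and the determinant is algebraic by the above.\qed

\begin{thebibliography}{HNY}

\bibitem[Bie]{Bie} P. Bieker. A higher Gross--Zagier type formula for moduli of shtukas at deeper level. arXiv:2607.07531.

\bibitem[De1]{Del1} P. Deligne. Letter to J.-P. Serre (1974). Appendix to S. Bloch and H. Esnault, Gau\ss--Manin determinants for rank 1 irregular connections on curves. Math. Ann. 321 (2001), 15--87.

\bibitem[De2]{Del2} P. Deligne. La conjecture de Weil. II. Publ. Math. IH\'ES 52 (1980), 137--252.

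\bibitem[GJ]{GJ} R. Godement and H. Jacquet. Zeta functions of simple algebras. Lecture Notes in Math. 260, Springer, 1972.

\bibitem[GZ]{GZ} B. Gross and D. Zagier. Heegner points and derivatives of $L$-series. Invent. Math. 84 (1986), 225--320.

\bibitem[HNY]{HNY} J. Heinloth, B.-C. Ng\^o and Z. Yun. Kloosterman sheaves for reductive groups. Ann. of Math. 177 (2013), 241--310.

\bibitem[KY]{KY} M. Kamgarpour and L. Yi. Geometric Langlands for hypergeometric sheaves. Trans. Amer. Math. Soc. 374 (2021), 8435--8481.

\bibitem[Ka1]{Kat1} N. Katz. Exponential sums and differential equations. Ann. of Math. Studies 124, Princeton, 1990.

\bibitem[Ka2]{Kat2} N. Katz. Twisted $L$-functions and monodromy. Ann. of Math. Studies 150, Princeton, 2002.

\bibitem[Kon]{Kon} T. Kondo. On Gaussian sums attached to the general linear groups over finite fields. J. Math. Soc. Japan 15 (1963), 244--255.

\bibitem[LP]{LP} T. Lam and P. Pylyavskyy. Total positivity in loop groups, I: Whirls and curls. Adv. Math. 230 (2012), 1222--1271.

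\bibitem[Lau]{Lau} G. Laumon. Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil. Publ. Math. IH\'ES 65 (1987), 131--210.

\bibitem[LW]{LW} A. Logan and J. Weinstein. Higher modularity of elliptic curves over function fields. Preprint, 2022.

\bibitem[OA1]{OA1} OpenAI. The rational Hodge conjecture for CM abelian varieties. Preprint, github.com/openai/math, 2026.

\bibitem[OA2]{OA2} OpenAI. The rational Hodge conjecture for products of K3 surfaces. Preprint, github.com/openai/math, 2026.

\bibitem[Qiu]{Qiu} C. Qiu. The Gross--Zagier--Zhang formula over function fields. Math. Ann. 384 (2022).

\bibitem[RT]{RT} H.-G. R\"uck and U. Tipp. Heegner points and $L$-series of automorphic cusp forms of Drinfeld type. Doc. Math. 5 (2000), 365--444.

\bibitem[Sch]{Sch} C. Schoen. Hodge classes on self-products of a variety with an automorphism. Compositio Math. 65 (1988), 3--32.

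\bibitem[Ulm]{Ulm} D. Ulmer. Geometric non-vanishing. Invent. Math. 159 (2005), 133--186.

\bibitem[Vis]{Vis} A. Vistoli. Intersection theory on algebraic stacks and on their moduli spaces. Invent. Math. 97 (1989), 613--670.

\bibitem[YZ]{YZ} Z. Yun and W. Zhang. Shtukas and the Taylor expansion of $L$-functions. Ann. of Math. 186 (2017), 767--911.

\end{thebibliography}
\end{document}
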